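\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{df}{Definition}[section]
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\newtheorem{rem}[df]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\osc}{osc}

\title[Non-abelian vortices and inner functions]
{Non-abelian vortex equations with essential singularities and matrix inner functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Kobayashi--Hitchin type correspondence at essential singularities. For a reductive group and a uniformly stable field of finite order on a punctured Riemann surface, all solutions of the vortex equation are classified by holomorphic data, in which matrix inner functions replace parabolic structures. For a non-abelian group the space of solutions is a point or has infinite dimension, and we determine which case occurs. As a geometric application, we classify the harmonic metrics of every $SL(n,\R)$-Higgs bundle on $\C$ with characteristic polynomial $\lambda^n-q$, where $q$ is a nonconstant entire function of finite order. They correspond to self-dual shift-invariant subspaces preserved by the Higgs field. We also show that the correspondence is false in infinite order.
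\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a connected algebraic group of complex matrices which has positive dimension and is closed under conjugate transpose. Let $K$ be its unitary subgroup, and let $V$ be a rational representation of $G$ with a $K$-invariant Hermitian norm. A point $h=\gamma^*\gamma$ of the symmetric space $\PP=\{\gamma^*\gamma:\gamma\in G\}$ defines the norm $|v|_h=|\gamma v|$ on $V$. Denote by $\mu_h(v)$ the gradient of the function $h\mapsto|v|_h^2$.

Let $X$ be a compact Riemann surface with a nonempty finite set removed, and let $\Phi=\Phi(z)dz$ be a holomorphic $V$-valued $1$-form on $X$. A \emph{metric} is a smooth map to $\PP$. The subject of this paper is the set $\Sol(\Phi)$ of all metrics on $X$ which satisfy the vortex equation
\begin{equation}\label{main}
F_h=\mu_h(\Phi(z)),\qquad F_h:=4\partial_{\bar z}(h^{-1}\partial_zh).
\end{equation}
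No condition on $h$ is imposed at the punctures.

If $G=\C^*$ acts on $\C^2$ with weights $1$ and $1-k$, where $k\geq2$, and $\Phi=(1,\phi/\sqrt{k-1})dz$, then $h=e^w$ and Equation (\ref{main}) reads
\begin{equation}\label{scalar}
\triangle w=e^w-|\phi|^2e^{-(k-1)w}.
\end{equation}
For $k=2,3$ it governs harmonic maps to $\mathbb H^2$ and hyperbolic affine spheres. The diagonal torus of $SL(n,\C)$ acting on cyclic matrices gives the Toda equation. The group $SO(n,\C)$ acting on symmetric matrices gives Hitchin's equation \cite{Hitchin} for $SL(n,\R)$.

When the invariants of a Higgs field are meromorphic, its harmonic metrics are classified by parabolic structures. This is the work of Simpson \cite{Simpson90}, Biquard--Boalch \cite{BB} and Mochizuki \cite{Mochizuki}; see \cite{VW} for a related classification of vortices of finite energy. Much less is known at an essential singularity. Li \cite{Li} proved that Equation (\ref{scalar}) has one solution on $\C$ if $\phi$ is a nonzero polynomial, and at least two if $\phi$ is transcendental with finitely many zeros. She asked about functions with infinitely many zeros. Li and Mochizuki \cite{LM2} classified the solutions of the Toda equation for differentials with ``multiple growth orders'', such as finite sums of exponentials of polynomials. These solutions are the \emph{diagonal} harmonic metrics of a cyclic Higgs bundle, and they form a finite product of simplices. For real harmonic metrics which need not be diagonal, they proved existence for all generically regular semisimple Higgs fields, and gave a classification in the meromorphic case \cite{LM3}.

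We classify all solutions at essential singularities of finite order, for groups which need not be abelian. Put $m(v)=\inf_h|v|_h$. A vector is \emph{stable} if its orbit is closed and its stabilizer is finite. We make two assumptions.
\begin{itemize}
\item[(A)] (Uniform stability) The values of $\Phi$ lie in a closed $G$-invariant complex cone $Y\subset V$ in which every vector with $m(v)>0$ is stable.
\item[(B)] (Finite order) Near each puncture, in a coordinate $z$ with a simple pole there, $m(\Phi(z))$ is unbounded and is at most $\exp(|z|^a)$ for some $a>0$.
\end{itemize}
Assumption (A) is automatic for Equation (\ref{scalar}), for the Toda equation, and for $SL(n,\R)$-Higgs bundles with characteristic polynomial $\lambda^n-q$.

For a conformal metric $g=\rho^2|dz|^2$ on $X$, set
\[\psi=\log\big(m(\Phi(z))/\rho\big),\qquad T=\{\psi<0\}.\]
We fix $g$ so that it is a constant multiple of $|dz|^2$ near each puncture, it is flat on $T$, and the components of $T$ are simply connected. Such a $g$ always exists, and on $\C$ any constant multiple of $|dz|^2$ will do (Lemma \ref{reference}). A component of $T$ is \emph{bounded} if it is relatively compact in $X$. Let $T_\infty$ be the union of the unbounded components.

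\begin{df}
An inner structure on $\Phi$ is a holomorphic map $\gamma:T\to G$ such that $\gamma\Phi$ has norm at most $1$ with respect to $g$, taken modulo left multiplication by locally constant maps $T\to K$. We identify it with the flat metric $b=\gamma^*\gamma$ on $T$. The set of inner structures is denoted by $\Inn(\Phi)$.
\end{df}

The norm of $\gamma\Phi$ necessarily tends to $1$ at $\partial T$, which explains the name. Both $\Sol(\Phi)$ and $\Inn(\Phi)$ carry the topology of locally uniform convergence, and $d$ denotes the distance in $\PP$. Our first main theorem is the correspondence.

\begin{thm}\label{correspondence}
Assume (A) and (B). For each $h\in\Sol(\Phi)$ there is exactly one $b\in\Inn(\Phi)$ such that
\begin{equation}\label{adapted}
d(h,b)=O(\log|z|)\quad\text{on $T_\infty$, near each puncture.}
\end{equation}
The map $h\mapsto b$ is a homeomorphism $\Sol(\Phi)\to\Inn(\Phi)$ of nonempty compact spaces.
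\end{thm}

The second one settles the uniqueness problem for these fields.

\begin{thm}\label{dichotomy}
Assume (A) and (B). Equation (\ref{main}) has a unique solution if and only if no component of $T$ carries a harmonic function $\eta$ with $0<\eta\leq-\psi$. If uniqueness fails and $G$ is not abelian, then $\Sol(\Phi)$ contains topological balls of every finite dimension.
\end{thm}

So the finite-dimensional picture of \cite{LM2} is special to abelian groups. The criterion has a classical form. A nonconstant entire function $\phi$ becomes an inner function on each component of $\{|\phi|<1\}$, once this component is mapped conformally to the disk. We say that $\phi$ is of \emph{Blaschke type} if all these inner functions are Blaschke products. When $e^\psi$ is a power of $|\phi|$, as for Equation (\ref{scalar}), the criterion says that $\phi$ is of Blaschke type. For instance, $\sin\pi z$ is of Blaschke type, since all the components are bounded, while $e^z$ is not.

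The growth assumption cannot be removed from either theorem.

\begin{thm}\label{infinite}
For every $k\geq2$ there is an entire function $\phi$ such that $\min_{|z|=t_j}|\phi|\to\infty$ for a sequence $t_j\to\infty$, and Equation (\ref{scalar}) has more than one solution on $\C$.
\end{thm}

For this $\phi$ all components of $T$ are bounded, so $\Inn(\Phi)$ is a point.

\begin{rem}
We obtain no classification in infinite order. Assumption (A) also leaves out Higgs fields for which two eigenvalues can be arbitrarily close relative to the largest one.
\end{rem}

Solving Dirichlet problems on an exhaustion, and comparing solutions with a pointwise canonical metric, are methods of \cite{LM2,LM3}. The Phragm\'en--Lindel\"of principle and Nevanlinna's formula on sectors are used in \cite{LM2}. A different link between inner functions and curvature equations, on the disk, is developed in \cite{KR,Ivrii}. The main new step here is Proposition \ref{comparison}. It uses $\log|\Phi|_h$ as a potential for the full curvature of $h$, so that neither a diagonal form of $h$ nor the shape of $T$ is needed.

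\subsection{Geometric Applications}
\subsubsection{Harmonic maps to $SL(n,\R)/SO(n)$}
An $SL(n,\R)$-Higgs bundle on $\C$ is given, after a trivialization, by an entire function $f$ with values in the traceless symmetric $n\times n$ matrices. Its harmonic metrics are required to be compatible with the symmetric pairing. Each of them defines a harmonic map $\C\to SL(n,\R)/SO(n)$.

Suppose $\det(\lambda-f)=\lambda^n-q$, where $q$ is nonconstant of finite order. Identify a component $T_0$ of $\{|q|<1\}$ with the disk $\{|\zeta|<1\}$, and let $S$ be the singular inner factor of $q$ there. We will see that $f$ is conjugate, by a holomorphic map $T_0\to SO(n,\C)$, to a function $f_0$ of operator norm at most $1$. Fix such a conjugation. Let $H^2\subset L^2(S^1,\C^n)$ be the Hardy space. A \emph{lattice} on $T_0$ is a closed subspace $M\subset L^2(S^1,\C^n)$ such that
\[\zeta M\subset M,\qquad f_0M\subset M,\qquad S^pH^2\subset M\subset S^{-p}H^2\ \text{ for some }p,\]
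and $M$ is its own annihilator for the bilinear form $\oint u^{t}v\,d\zeta$.

\begin{thm}\label{Higgs}
Let $n\geq2$, and let $f$ and $q$ be as above.\\
(1) The harmonic metrics are in bijection with the choices of one lattice on each unbounded component of $\{|q|<1\}$.\\
(2) The harmonic metric is unique if and only if $q$ is of Blaschke type. Otherwise, if $n\geq3$, the harmonic metrics form a compact space of infinite dimension.\\
(3) For all $c\in\C$ outside a set of logarithmic capacity zero, every $SL(n,\R)$-Higgs bundle with characteristic polynomial $\lambda^n-(q-c)$ has a unique harmonic metric.
\end{thm}

For example, the Higgs bundle of the Hitchin section with cubic differential $e^zdz^3$ has an infinite-dimensional space of harmonic metrics, each giving a minimal plane in $SL(3,\R)/SO(3)$. The diagonal ones, which are the affine spheres, form only an interval \cite{LM2}.

\subsubsection{Harmonic maps to $\mathbb H^2$}
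For $n=2$ the result can be stated for all harmonic maps at once. The derivative $\partial u$ is allowed to vanish.

\begin{thm}\label{plane}
Let $q$ be a nonconstant entire function of finite order. Consider the harmonic maps $u:\C\to\mathbb H^2$ with Hopf differential $qdz^2$, modulo $PSL(2,\R)$. They are in bijection with the holomorphic factorizations $q=\alpha\beta$ on $\{|q|<1\}$ satisfying $|\alpha|,|\beta|\leq1$, modulo locally constant factors of modulus one.
\end{thm}

\section{Main tools}
Through Section \ref{uniqueness} we assume (A) and (B). Positive constants $c,C$ may change from line to line. In this section norms and Laplacians are computed in a local coordinate.

\subsection*{Minimal vectors}
We identify $T_h\PP$ with the $h$-self-adjoint elements $\xi$ of the Lie algebra of $G$. Then $|\xi|^2=\tr\xi^2$, and the geodesics are $he^{t\xi}$. We have $\tr(\mu_h(v)\xi)=\langle\xi v,v\rangle_h$, and the Hessian of $h\mapsto|v|_h^2$ is $|\xi v|_h^2$.

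We use the following facts from Kempf--Ness theory \cite{KN,Schwarz}. One has $\mu_h(v)=0$ if and only if $|v|_h=m(v)$. The function $m$ is continuous, and it is comparable to $\max_i|P_i|^{1/\deg P_i}$, where the $P_i$ are homogeneous generators of the invariant polynomials. For stable $v$ the infimum $m(v)$ is attained at a unique point $h_v$. It depends smoothly on $v$, since the Hessian is positive definite. We write $h_\circ=h_{\Phi(z)}$; this metric is defined off the discrete set where $m(\Phi)=0$.

\begin{lem}\label{algebra}
(1) $|\mu_h(v)|\leq C|v|_h^2$. If $|v|_h\geq2m(v)$, then $|\mu_h(v)|\geq c|v|_h^2$.\\
(2) If $v\in Y$ and $m(v)>0$, then $\log\frac{|v|_h}{m(v)}\geq c\min\{d(h,h_v),d(h,h_v)^2\}$. In particular
\begin{equation}\label{tocanonical}
d(h,h_v)\leq1+C\log\frac{|v|_h}{m(v)}.
\end{equation}
(3) If moreover $m(v)<1$, the segment from $h$ to $h_v$ contains a point $h'$ with $|v|_{h'}<1$ and $d(h,h')<C(1+\log^+|v|_h)$.
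\end{lem}
\begin{proof}
In (1) we may take $h=1$ and $|v|=1$, and use compactness. Next, the set $\{v\in Y:|v|=1,\ \mu_1(v)=0\}$ is compact and consists of stable vectors. For such $v$ and a unit vector $\xi\in T_1\PP$, the vector $\xi v$ is nonzero and orthogonal to $v$. So $t\mapsto\log|v|_{e^{t\xi}}$ has a critical point at $0$ and a positive second derivative. By compactness and invariance,
\[\tfrac{d}{dt}\log|v|_{h_t}\geq c\min\{t,1\}\]
for all $v\in Y$ with $m(v)>0$ and all unit speed geodesics $h_t$ starting at $h_v$. Integration gives (2) and (3).
\end{proof}

\subsection*{Two differential inequalities}
For any metric $h$, the Bochner formula gives
\begin{equation}\label{bochner}
\triangle\log|\Phi|_h^2\geq\frac{\tr(F_h\,\mu_h(\Phi))}{|\Phi|_h^2}.
\end{equation}
In particular $\log|\Phi|_b$ is subharmonic if $b$ is \emph{flat}, that is, $F_b=0$. On a simply connected domain the flat metrics are the maps $\gamma^*\gamma$ with $\gamma$ holomorphic into $G$, as one sees by solving $\gamma^{-1}\partial\gamma=b^{-1}\partial b$. The map $\gamma$ is unique up to a constant left factor in $K$.

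The second inequality goes back to Donaldson and Simpson \cite{Donaldson,Simpson88}. Let $h_2=h_1e^s$, $D=d(h_1,h_2)=|s|$ and $E_i=F_{h_i}-\mu_{h_i}(\Phi)$. Where $D>0$,
\begin{equation}\label{distance}
\triangle D\geq-|E_1|-|E_2|+\frac1D\int_0^1|s\Phi|^2_{h_1e^{ts}}\,dt.
\end{equation}
Indeed, let $\partial_1=\partial_z+[h_1^{-1}\partial_zh_1,\cdot\,]$. Then $F_{h_2}-F_{h_1}=4\partial_{\bar z}(e^{-s}\partial_1e^s)$ and $\tr(se^{-s}\partial_1e^s)=\frac12\partial_zD^2$. Hence
\[\tfrac12\triangle D^2=\tr\big(s(F_{h_2}-F_{h_1})\big)+4\tr(\partial_{\bar z}s\cdot e^{-s}\partial_1e^s).\]
In an $h_1$-orthonormal eigenbasis of $s$, the last term is
\[4\sum_{i,j}\frac{e^{s_j-s_i}-1}{s_j-s_i}|(\partial_1s)_{ij}|^2\geq4\sum_i|(\partial_1s)_{ii}|^2\geq|\nabla D|^2.\]
Finally, $\tr(s(\mu_{h_2}-\mu_{h_1}))$ is the integral in (\ref{distance}), by the formula for the Hessian.

Letting $\epsilon\to0$ in $\max\{D,\epsilon\}$, we get $\triangle D\geq-|E_1|-|E_2|$ weakly everywhere. So the distance between two solutions is subharmonic. Taking $\Phi=0$ shows the same for two flat metrics.

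\subsection*{A priori estimates}
The next lemma is a form of the Ahlfors lemma and of Simpson's main estimate \cite{Simpson90}. It does not use (A) or (B).

\begin{lem}\label{ahlfors}
Let $h$ solve Equation (\ref{main}) on a domain $\Omega$ and be continuous on $\overline\Omega$. Let $x\in\Omega$, and let $B=\overline{B(x,r)}$ be a coordinate disk. If $m(\Phi)\leq M$ on $B$ and $|\Phi|_h\leq2M$ on $B\cap\partial\Omega$, then $|\Phi|_h(x)\leq C(M+1/r)$.
\end{lem}
\begin{proof}
Where $|\Phi|_h>2M$, the function $u=\log|\Phi|_h^2$ satisfies $\triangle u\geq ce^u$, by (\ref{bochner}) and Lemma \ref{algebra}(1). Consider
\begin{equation}\label{barrier}
\omega=\log\frac{\Lambda r^4}{(r^2-|z-x|^2)^2},\qquad\triangle\omega=\frac{8}{\Lambda r^2}e^\omega,
\end{equation}
with $\Lambda=\max\{4M^2,8/(cr^2)\}$. A positive maximum of $u-\omega$ would be interior, with $\triangle(u-\omega)>0$ there. Hence $u(x)\leq\log\Lambda$.
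\end{proof}

\begin{lem}\label{gradient}
Let $h$ be a metric on $B(0,r)$, $r\leq1$, with $d(h,1)\leq A$ and $|F_h|\leq A$. Then $|\nabla h(0)|\leq C_A(r+r^{-1}\osc h)$, where $h$ is regarded as a matrix function.
\end{lem}
\begin{proof}
Rescale to the unit disk, so that $|F_h|\leq Ar^2$. Write $h=\gamma^*\gamma$, where the columns of $\gamma^{-1}$ form an orthonormal frame which is parallel along rays for the Chern connection. In this radial gauge the connection form is bounded in terms of the curvature. Its $(0,1)$-part is $-(\bar\partial\gamma)\gamma^{-1}$. So $\gamma$ and $\bar\partial\gamma$ are bounded, and $h$ satisfies a uniform H\"older estimate on $B(0,1/2)$. The oscillation $\epsilon$ of $h$ on $B(0,r_0)$ is therefore as small as we wish for a suitable $r_0=r_0(A)$.

We conclude as in Heinz \cite{Heinz}. We have $\triangle h=4h_{\bar z}h^{-1}h_z+hF_h$. Let $Q=\max(r_0-|z|)|\nabla h|$ be attained at $z_1$. For $0<\theta\leq1/2$, the gradient estimate for Poisson's equation on $B(z_1,\theta(r_0-|z_1|))$ gives
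\[Q\leq C_1(\epsilon/\theta+\theta Q^2+r^2),\]
with $C_1$ independent of $r_0$. Arrange $8C_1^2\epsilon\leq1$ and take $\theta=\min\{1/2,1/(2C_1Q)\}$. Then $Q\leq4C_1(\epsilon+r^2)$.
\end{proof}

\begin{lem}\label{compact}
A sequence of solutions on domains exhausting $X$ has a subsequence converging smoothly to a solution. A sequence of flat metrics, with locally uniformly bounded $|\Phi|_b$, on domains exhausting an open subset of $X$ has a smoothly convergent subsequence.
\end{lem}
\begin{proof}
In the first case $|\Phi|_h$ and $|F_h|$ are locally bounded by Lemma \ref{ahlfors}. In both cases (\ref{tocanonical}) bounds the metrics locally away from the zeros of $m(\Phi)$. Inequality (\ref{distance}) with $h_1=1$, and with $\Phi=0$ in the flat case, extends the bound across these zeros. Now apply Lemma \ref{gradient} and elliptic regularity.
\end{proof}

\subsection*{The Dirichlet problem}
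For flat metrics and for Hitchin's equation, the following is due to Donaldson \cite{Donaldson}.

\begin{prop}\label{dirichlet}
Let $\Omega\Subset X$ have smooth boundary. For any holomorphic field $\Phi$, including $\Phi=0$, Equation (\ref{main}) has a solution on $\overline\Omega$ with any given smooth boundary values.
\end{prop}
\begin{proof}
Extend the boundary values to a metric $h_0$ on $\overline\Omega$. For $0\leq t\leq1$ we solve $F_h=t\mu_h(\Phi)$ with boundary values $h_0^t$. For $t=0$ take $h=1$.

The operator $h^{1/2}(F_h-t\mu_h(\Phi))h^{-1/2}$ takes values in $T_1\PP$. At a solution, its linearization is conjugate to an operator $L$ with principal part $\triangle$. For $\xi$ vanishing on $\partial\Omega$,
\[-\int\tr(\xi L\xi)=\int4|\partial_{\bar z}\xi|_h^2+t|\xi\Phi|_h^2.\]
So $L$ is injective. It has index zero, hence the set of solvable $t$ is open.

For a solution $h$, (\ref{distance}) gives $\triangle d(h,h_0^t)\geq-C$. Thus $d(h,h_0^t)\leq C\operatorname{dist}(\cdot,\partial\Omega)$, uniformly in $t$, and $h$ and $F_h$ are bounded. Lemma \ref{gradient}, on disks of radius comparable to the distance to $\partial\Omega$, bounds $\nabla h$ on $\Omega$. Then $\triangle h$ is bounded. The $L^p$ and Schauder estimates show that the set of solvable $t$ is closed.
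\end{proof}

\subsection*{The Milloux--Schmidt inequality}(see \cite{HKN})
Let $u\leq M$ be subharmonic on $B(0,R)$, where $M>0$. If $\inf_{|z|=t}u\leq0$ for all $0<t<R$, then $u(z)\leq\frac{4M}{\pi}\arctan\sqrt{|z|/R}$.

\medskip
We also use that a subharmonic function on $X$ which is bounded above is constant.

\section{Estimates at the punctures}
\begin{lem}\label{reference}
The function $\log m(\Phi(z))$ is subharmonic in every local coordinate. A metric $g$ with the properties listed in the introduction exists. On $\C$, every constant multiple of $|dz|^2$ has them.
\end{lem}
\begin{proof}
Near a point $z_0$ with $m(\Phi)>0$, choose a holomorphic $\gamma$ with $\gamma^*\gamma=h_\circ+O(|z-z_0|^2)$. Since $h_\circ$ is the minimizer, $\log|\gamma\Phi|-\log m(\Phi)=O(|z-z_0|^4)$. So $\triangle\log m(\Phi)(z_0)\geq0$. This proves the first claim, and the last one follows from the maximum principle.

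In general, take $g_0=|dz|^2$ on disjoint ends $\{|z|\geq R_0\}$ whose boundaries contain no zero of $m(\Phi)$. Take $g_0$ Euclidean on small coordinate disks around the finitely many other zeros. In each end, a component of $\{m(\Phi)>\max_{|z|=R_0}m(\Phi)\}$ is unbounded. Join it to $\{|z|=R_0\}$ by an arc avoiding the zeros. For $g=\epsilon g_0$ with $\epsilon$ small, $T$ lies in the ends and the disks, and misses these connected sets. Every Jordan curve in $T$ then bounds a disk on which $\psi$ is subharmonic, hence negative.
\end{proof}

From now on $|\Phi|_h$, $F_h$ and $\triangle$ are normalized by $g$, and we write $m=e^\psi$. Inequality (\ref{bochner}) holds wherever $g$ is flat. We rescale $z$ so that $g=|dz|^2$ near each puncture, and call a point \emph{far} if $|z|$ exceeds a large fixed constant. The inner structures are the flat metrics $b$ on $T$ with $|\Phi|_b\leq1$.

\begin{lem}\label{ell}
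There is a smooth function $\ell\geq1$ on $X$ with $\ell=\log|z|+O(1)$ at each puncture and $\triangle\ell\leq-e^{-4\ell}$ on $T$.
\end{lem}
\begin{proof}
Let $\ell_0$ be smooth and equal to $\log|z|$ near the punctures. The function $\triangle(\ell_0-e^{-2\ell_0})+4e^{-4\ell_0}$ has compact support. Modify it on a disk outside $T$ so that its integral vanishes. It is then $\triangle u$ for a function $u$ which is smooth on the compactified surface. Take $\ell=\ell_0-e^{-2\ell_0}-u+C$ with $C$ large.
\end{proof}

\begin{lem}\label{disks}
There are $N,C_0>0$ and a union $E$ of disks in the ends with the following properties.\\
(1) Every far point is the center of a circle of radius less than $1$ which misses $E$.\\
(2) If $x\notin E$ is far, then $\osc\psi\leq C_0$ on $B(x,2|x|^{-N})$.\\
(3) At each puncture there are points $x_j\to\infty$ such that, on $B(x_j,|x_j|^{-N})$, we have $m>1$ and $d(h,h_\circ)\leq C$ for all $h\in\Sol(\Phi)$.
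\end{lem}
\begin{proof}
Let $f_i$ be those functions $P_i(\Phi(z))$ which do not vanish identically. Each is the product of an entire function of finite order and a function meromorphic at $\infty$. Choose $L$ so that $\sum|y|^{-L}<\infty$, summing over the far zeros $y$ of the $f_i$. By Hadamard's factorization there is $N_0$ such that $|f_i'/f_i|\leq|z|^{N_0}$ at far points outside the disks $B(y,|y|^{-L})$. Let $E$ be the union of the doubled disks. Property (1) holds because the radii are summable. If $N>\max\{L,N_0\}$, the disk in (2) misses the disks $B(y,|y|^{-L})$, and each $\log|f_i|$ has bounded oscillation on it. This gives (2).

Suppose some $f_i$ has an essential singularity. There are arbitrarily large circles $\{|z|=R\}$ missing $E$, and the maximum of $m$ on them grows faster than any power of $R$. So there are $x_j\notin E$ with $m(x_j)\geq|x_j|^N$. By (2) and Lemma \ref{ahlfors}, $|\Phi|_h\leq Cm$ on $B(x_j,|x_j|^{-N})$. If instead all $f_i$ are meromorphic at $\infty$, then $m$ is comparable to a positive power of $|z|$. In that case Lemma \ref{ahlfors} with $r=1$ gives $|\Phi|_h\leq Cm$ at all far points. In both cases (3) follows from (\ref{tocanonical}).
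\end{proof}

Let $T^\sharp$ be the union of those components of $T$ which are unbounded or contain a disk $B(x,|x|^{-N})$ with $x$ far.

\begin{lem}\label{polynomial}
There is $A$ with the following property. Let $h$ be a solution on $X$, or on a smooth domain $\Omega\Subset X$ with $|\Phi|_h\leq2\max\{1,m\}$ on $\partial\Omega$. Then $\log|\Phi|_h\leq A\ell$ at all points of $\overline{T^\sharp}$ where $h$ is defined.
\end{lem}
\begin{proof}
Let $y\in T^\sharp$ be far. The component of $y$ is not contained in $B(y,t)$ for any $t<(2|y|)^{-N}$. So $\psi$ is negative somewhere on each circle $\partial B(y,t)$ with such $t$. Also $\psi\leq C|y|^a$ on $B(y,1)$. The Milloux--Schmidt inequality gives $\psi\leq1$ on $B(y,|y|^{-N-2a-1})$. Apply Lemma \ref{ahlfors} on this disk. On the remaining compact part of $X$, apply it on disks of a fixed size.
\end{proof}

\begin{lem}\label{liouville}
Let $D\geq0$ be subharmonic on $X$. Suppose that $D\leq C\ell$, and that $D$ is bounded on the union of the disks in Lemma \ref{disks}(3). Then $D$ is constant.
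\end{lem}
\begin{proof}
Fix a puncture. The mean and the maximum of $D$ on $\{|z|=R\}$ are convex in $\log R$. Both equal $(\kappa+o(1))\log R$ with the same $\kappa\geq0$, since both compute the Lelong number of $D(1/\zeta)+C\log|\zeta|$ at $0$. It follows that the average of $D$ on $B(x_j,|x_j|/2)$ is $(\kappa+o(1))\log|x_j|$.

The Riesz measure $\nu$ of $D$ is finite near the puncture, because the mean has bounded slope. By Jensen's formula, the averages of $D$ on $B(x_j,|x_j|/2)$ and on $B(x_j,|x_j|^{-N})$ differ by at most
\[\nu\big(B(x_j,|x_j|/2)\big)(N+1)\log|x_j|=o(\log|x_j|).\]
Hence $\kappa=0$. By convexity the maximum is nonincreasing in $R$. So $D$ is bounded, hence constant.
\end{proof}

\section{The correspondence}
The following proposition gives a maximum principle for the distance between a solution and a flat metric. Its constant does not depend on the domain.

\begin{prop}\label{comparison}
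Let $W\subset T$ be open and relatively compact in $X$. Let $h$ be a solution and $b$ a flat metric on $W$, both continuous on $\overline W$. Suppose that
\[|\Phi|_b\leq1\ \text{ and }\ \log|\Phi|_h\leq A\ell\ \text{ on }W,\qquad d(h,b)\leq A\ell\ \text{ on }\partial W.\]
Then $d(h,b)\leq C_A\ell$ on $W$.
\end{prop}
\begin{proof}
Let $W'=\{x\in W:m<e^{-2\ell}\}$. On $W\setminus W'$ both metrics lie within $C\ell$ of $h_\circ$, by (\ref{tocanonical}). So $d(h,b)\leq C\ell$ on $\overline W\setminus W'$, and in particular on $\partial W'$.

Set $U=\log(|\Phi|_h^2+e^{-4\ell})$, so that $-4\ell\leq U\leq C\ell$. The function $\log(e^x+e^y)$ is convex and $\ell$ is superharmonic on $T$. Hence (\ref{bochner}) gives
\[\triangle U\geq\frac{|F_h|^2}{|\Phi|_h^2+e^{-4\ell}}.\]
Consider a point of $W'$. If $|\Phi|_h\geq2e^{-2\ell}$, then $|\Phi|_h\geq2m$, and Lemma \ref{algebra}(1) yields $\triangle U\geq c|F_h|$. Otherwise $|F_h|\leq Ce^{-4\ell}\leq-C\triangle\ell$. Since $\triangle U$ and $-\triangle\ell$ are both nonnegative,
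\[|F_h|\leq C_1\triangle(U-\ell)\quad\text{on }W'.\]
By (\ref{distance}) with the field $0$, we have $\triangle d(h,b)\geq-|F_h|$. So $d(h,b)+C_1U-C_2\ell$ is subharmonic on $W'$ for every $C_2\geq C_1$. For $C_2$ large, depending on $A$, it is nonpositive on $\partial W'$. Therefore $d(h,b)\leq(C_2+4C_1)\ell$ on $W'$.
\end{proof}

Given $b\in\Inn(\Phi)$, define $\hat b=b$ on $T$ and $\hat b=h_\circ$ on $X\setminus T$. On $T$ we have $m\leq|\Phi|_b\leq1$, and $m=1$ on $\partial T$. So $\hat b$ is continuous by Lemma \ref{algebra}(2). It satisfies $|\Phi|_{\hat b}\leq\max\{1,m\}$.

\begin{prop}(Existence)\label{existence}
There is a constant $C$ such that the inequality
\begin{equation}\label{uniform}
d(h,b)\leq C\ell\quad\text{on }T_\infty
\end{equation}
is satisfied by some $b\in\Inn(\Phi)$ for each given $h\in\Sol(\Phi)$, and by some $h\in\Sol(\Phi)$ for each given $b\in\Inn(\Phi)$.
\end{prop}
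\begin{proof}
We first record a construction. Exhaust a component $T_0$ of $T$ by smooth domains $\Omega_j\Subset T_0$ with $m>0$ on $\partial\Omega_j$. Prescribe smooth boundary values for which the norm of $\Phi$ is at most $1$, for instance $h_\circ$. Let $b_j$ be the flat metrics given by Proposition \ref{dirichlet}. Since $\log|\Phi|_{b_j}$ is subharmonic, $|\Phi|_{b_j}\leq1$. By Lemma \ref{compact}, a subsequence converges to a flat metric $b$ on $T_0$ with $|\Phi|_b\leq1$. In particular $\Inn(\Phi)$ is nonempty.

Let $h$ be given. On the bounded components, use the boundary values $h_\circ$. On an unbounded component, Lemmas \ref{algebra}(3) and \ref{polynomial} give at each point of $\partial\Omega_j$ a point $h'$ of the segment $[h,h_\circ]$ with $|\Phi|_{h'}<1$ and $d(h,h')<C\ell$. These conditions are open, and are convex in the parameter of the segment. So a partition of unity produces a smooth $h'$ satisfying them. With these boundary values, Proposition \ref{comparison} gives $d(h,b_j)\leq C\ell$ on $\Omega_j$. The limit satisfies (\ref{uniform}).

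Now let $b$ be given. Exhaust $X$ by smooth domains $X_j$. Let $h_j$ be a solution on $X_j$ whose boundary values approximate $\hat b$ so well that $d(h_j,\hat b)\leq1$ and $|\Phi|_{h_j}\leq2\max\{1,m\}$ on $\partial X_j$. Let $T_0$ be an unbounded component, and put $W=T_0\cap X_j$. Lemma \ref{polynomial} gives $\log|\Phi|_{h_j}\leq A\ell$ on $\overline W$. On $\partial T_0$ we have $m=1$ and $\hat b=h_\circ$. So (\ref{tocanonical}) shows that $d(h_j,\hat b)\leq C\ell$ on all of $\partial W$. By Proposition \ref{comparison}, a bound of the same form holds on $W$, uniformly in $j$ and $T_0$. Lemma \ref{compact} provides the required limit $h$.
\end{proof}

\begin{prop}(Rigidity)\label{rigidity}
Two inner structures, or two solutions, whose distance is $O(\ell)$ on $T_\infty$ are equal.
\end{prop}
\begin{proof}
For inner structures $b,b'$, put $D=d(\hat b,\hat b')$. This function is continuous, is subharmonic on $T$, and vanishes off $T$. So it is subharmonic on $X$ and vanishes on the bounded components of $T$. By Lemma \ref{liouville} it is constant, hence zero.

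For solutions $h,h'$, put $D=d(h,h')$, which is subharmonic on $X$. We claim that $D\leq C\ell$ everywhere. On $T_\infty$ this is assumed. On the boundary of a bounded component of $T^\sharp$ it follows from Lemma \ref{polynomial} and (\ref{tocanonical}), with a uniform constant. It then holds inside that component, because $\ell$ is superharmonic on $T$.

Next let $x\notin E\cup T^\sharp$ be far. Then $\psi(x)\geq-C_0$. Indeed, otherwise Lemma \ref{disks}(2) would give $B(x,|x|^{-N})\subset T$, so that $x\in T^\sharp$. By Lemmas \ref{disks}(2) and \ref{ahlfors},
\[|\Phi|_h(x)\leq C\big(m(x)+|x|^N\big)\leq C|x|^Nm(x),\]
and likewise for $h'$. So $D(x)\leq C\ell(x)$ by (\ref{tocanonical}). The bound now holds at all far points outside $E$. Lemma \ref{disks}(1) and the maximum principle extend it over $E$. This proves the claim.

By Lemmas \ref{disks}(3) and \ref{liouville}, $D$ is constant. If the constant were positive, (\ref{distance}) would give $\triangle D>0$ at every point where $\Phi$ is stable. Hence $D=0$.
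\end{proof}

\begin{proof}(of Theorem \ref{correspondence})
By Propositions \ref{existence} and \ref{rigidity}, condition (\ref{adapted}) defines a bijection between nonempty sets. Its graph is the set of pairs satisfying (\ref{uniform}), which is closed. Both spaces are metrizable, and they are compact by Lemma \ref{compact}. So the bijection is a homeomorphism.
\end{proof}

\section{Discussion on the uniqueness}\label{uniqueness}
By Theorem \ref{correspondence}, it is enough to study $\Inn(\Phi)$ on one component $T_0$ of $T$ at a time.

\begin{lem}\label{majorant}
For $b,b'\in\Inn(\Phi)$ there is a harmonic function $\eta$ on $T_0$ with $c\,d(b,b')\leq\eta\leq-\psi$.
\end{lem}
\begin{proof}
Put $D=d(b,b')$. By (\ref{tocanonical}), the subharmonic function $D+C\psi$ is bounded above on $T_0$ for a suitable $C$. It tends to $0$ at $\partial T_0$. Its positive part, extended by zero, is bounded and subharmonic on $X$, so it vanishes. Thus $D/C\leq-\psi$. The harmonic extensions of $D/C$ from the boundaries of an exhaustion of $T_0$ increase, and they stay below the superharmonic function $-\psi$. Let $\eta$ be their limit.
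\end{proof}

\begin{proof}(of Theorem \ref{dichotomy})
If there are two different inner structures, Lemma \ref{majorant} gives a positive $\eta$ on some component.

Conversely, let $\eta$ be harmonic on $T_0$ with $0<\eta\leq-\psi$. Write $\eta=\Re\tau$ with $\tau$ holomorphic. The function $\tau$ is not constant, because $\eta\to0$ at $\partial T_0$. Perform the first construction in the proof of Proposition \ref{existence} with boundary values $h_\circ$. The function $\log|\Phi|_{b_j}+\eta$ is subharmonic and equals $\psi+\eta\leq0$ on $\partial\Omega_j$. In the limit we obtain a holomorphic $\gamma_0:T_0\to G$ with $|\gamma_0\Phi|\leq e^{-\eta}$.

Let $\xi_1,\dots,\xi_p\in T_1\PP$ have operator norms on $V$ with sum at most $1$. Since $\|e^{\tau\xi_i}\|\leq e^{\eta\|\xi_i\|}$, the map
\[\gamma=e^{\tau\xi_1}\cdots e^{\tau\xi_p}\gamma_0\]
satisfies $|\gamma\Phi|\leq1$. Together with a fixed choice on the other components, it defines an inner structure which depends continuously on $(\xi_i)$. Suppose that $(\xi_i)$ and $(\xi_i')$ define the same structure. Then $\prod e^{t\xi_i}=u\prod e^{t\xi_i'}$ for some $u\in K$ and all $t\in\tau(T_0)$. This identity extends to all $t\in\C$, and $t=0$ gives $u=1$. For $p=1$ we get $\xi_1=\xi_1'$, so uniqueness fails.

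If $G$ is not abelian, there is a homomorphism $SL(2,\C)\to G$ with finite kernel which maps $SU(2)$ into $K$. We use the elementary factors of Potapov \cite{Potapov}. Fix $p$ and a small $\epsilon>0$. Let $\xi_i$ be the image of $\epsilon(2\Pi_i-1)$, where the $\Pi_i$ are orthogonal projections of rank one in $\C^2$ with $\Pi_i\Pi_{i+1}\neq0$. By the above, the inner structure determines the $SL(2,\C)$-valued function
\[t\mapsto\prod_{i=1}^p\big(e^{\epsilon t}\Pi_i+e^{-\epsilon t}(1-\Pi_i)\big).\]
The coefficient of $e^{p\epsilon t}$ is $\Pi_1\cdots\Pi_p\neq0$, and its range determines $\Pi_1$. Removing the first factor and repeating, we recover all the $\Pi_i$. So a nonempty open subset of $(\C\mathbb P^1)^p$ injects continuously into $\Inn(\Phi)$, for every $p$.
\end{proof}

\section{Functions of infinite order}
This section concerns Equation (\ref{scalar}) on $\C$, and $B_R=B(0,R)$. Call a pair $(\phi,R)$ \emph{good} if $\phi$ is entire, $\phi(0)=1$, and Equation (\ref{scalar}) has a solution $w$ near $\overline B_R$ with $w(0)<-1$. We modify good pairs in two ways.

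\begin{lem}\label{extend}
Let $(\phi,R)$ be good and $R'>R$. There are good pairs $(\phi_n,R')$ with $\phi_n\to\phi$ uniformly on $\overline B_R$.
\end{lem}
\begin{proof}
Let $w$ be defined on $\overline B_{r_1}$, where $R<r_1<R'$. Choose $r\in(R,r_1)$ so close to $r_1$ that
\begin{equation}\label{choice}
w(0)+\frac1{2\pi}\int_{r<|z|<r_1}e^w\log\frac{r_1}{|z|}<-1.
\end{equation}
Put $p_n=\Re(z/r)^n$ and $\phi_n=\phi\exp\big(\frac{k-1}2(z/r)^n\big)$. Let $w_n$ solve Equation (\ref{scalar}) for $\phi_n$ on $B_{R'+1}$, with boundary values $p_n$. Then $v_n=w_n-p_n$ vanishes on the boundary, and
\[\triangle v_n=e^{p_n}e^{v_n}-|\phi|^2e^{-(k-1)v_n}.\]

We claim that $v_n\to-\infty$ uniformly on $\partial B_{r_1}$. Fix $L>0$ and put $u_n=(v_n+L)^+$. Where $v_n>-L$ we have $\triangle v_n\geq e^{p_n}e^{v_n}-C_L$. So $\triangle u_n\geq-C_L$ weakly, and $u_n\leq C_L'$. Let $\mathcal A=\{r_1-\sigma\leq|z|\leq r_1+\sigma\}$ be an annulus inside $\{r<|z|<R'\}$.

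Suppose $x\in\mathcal A$ and $\cos(n\arg x)\geq1/2$. Then $p_n\geq\kappa^n/4$ on $B(x,c/n)$, with $c>0$ and $\kappa>1$ independent of $x$ and $n$. On this disk take the barrier $\omega$ of (\ref{barrier}) with $\Lambda=e^{-L}$. For large $n$ we have $\triangle v_n>\triangle\omega$ wherever $v_n>\omega$. Hence $v_n\leq\omega$, and $u_n(x)=0$.

Fix an integer $J$ and let $\delta=\sigma/J$. For large $n$, the points $x$ just considered fill at least a quarter of every disk $B(y,\delta)\subset\mathcal A$. The mean value inequality gives
\[u_n(y)\leq\tfrac34\sup_{B(y,\delta)}u_n+C_L\delta^2.\]
Iterating $J$ times, we find $u_n\leq(3/4)^JC_L'+4C_L\delta^2$ on $\partial B_{r_1}$. This is less than $1$ for large $J$. Since $L$ is arbitrary, the claim follows.

Thus $v_n<w$ on $\partial B_{r_1}$ for large $n$. Where $v_n>w$ we have $\triangle(v_n-w)\geq-e^w(1-e^{p_n})^+$. Therefore
\[w_n(0)=v_n(0)\leq w(0)+\frac1{2\pi}\int_{B_{r_1}}e^w(1-e^{p_n})^+\log\frac{r_1}{|z|}.\]
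Since $p_n\to0$ in $B_r$, (\ref{choice}) gives $w_n(0)<-1$ for large $n$.
\end{proof}

\begin{lem}\label{circle}
Let $(\phi,R)$ be good and $L>0$. There are good pairs $(\phi_n,t_n)$ with $t_n>R$ and $|\phi_n|>L$ on $\partial B_{t_n}$, such that $\phi_n\to\phi$ uniformly on $\overline B_R$.
\end{lem}
\begin{proof}
Let $w$ be defined on $\overline B_{r_1}$, and let $R<r<r_1$. Put $M=L+1+\max_{\overline B_{r_1}}|\phi|$ and
\[\phi_n=\phi+(z/r)^n,\qquad t_n=rM^{1/n},\qquad s_n=r(2M)^{1/n}.\]
For large $n$ we have $s_n<r_1$, and $|\phi_n|>L$ on $\partial B_{t_n}$. Let $w_n$ solve Equation (\ref{scalar}) for $\phi_n$ on $B_{s_n}$, with boundary values $w$. Where $w_n>w$,
\[\triangle(w_n-w)\geq-(|\phi_n|^2-|\phi|^2)^+e^{-(k-1)w}.\]
The right side is uniformly bounded on $B_{s_n}$ and tends to zero in $B_r$, while $s_n\to r$. Green's formula gives $w_n(0)\leq w(0)+o(1)$.
\end{proof}

\begin{proof}(of Theorem \ref{infinite})
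The pair $(1,R)$ is good for small $R$. Indeed, the solution on $B_{2R}$ with boundary value $-2$ lies between $-2$ and $0$, so it equals $-2+O(R^2)$. Apply Lemmas \ref{extend} and \ref{circle} alternately. We obtain good pairs $(\phi_j,t_j)$ such that $t_{j+1}>t_j+1$, $|\phi_j|>j$ on $\partial B_{t_j}$, and $|\phi_{j+1}-\phi_j|<2^{-j}$ on $\overline B_{t_j}$. The limit $\phi$ is entire, with $\phi(0)=1$ and $|\phi|\geq j-1$ on $\partial B_{t_j}$.

Let $w_j$ be the corresponding solutions. By Lemma \ref{ahlfors}, the functions $e^{w_j}$ and $|\phi_j|^2e^{-(k-1)w_j}$ are locally uniformly bounded. So $\triangle w_j$ is locally bounded, $w_j$ is locally bounded above, and $w_j(0)$ is bounded below. By Harnack's inequality and elliptic regularity, a subsequence converges to a solution $w$ for $\phi$ on $\C$. It satisfies $e^{kw(0)}<1=|\phi(0)|^2$. On the other hand, the solution for which $e^w|dz|^2$ is complete satisfies $e^{kw}\geq|\phi|^2$ everywhere \cite[Section 3]{Li}. So the two solutions are different.
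\end{proof}

\begin{rem}
For $k=3$ we obtain an affine spherical immersion of $\C$ whose Blaschke metric has positive curvature at the origin, although its Pick differential has no finite asymptotic value. Dumas and Wolf \cite{DW} asked whether positive curvature can occur for a polynomial, and Li \cite{Li} showed that it cannot.
\end{rem}

\section{Harmonic maps}
Let $q$ be a nonconstant entire function, and let $T_0$ be a component of $\{|q|<1\}$. A conformal map from the disk onto $T_0$ has finite radial limits almost everywhere. They lie in $\partial T_0$, so $q$ becomes an inner function. Write it as a Blaschke product times a singular factor $S$. The greatest harmonic minorant of $-\log|q|$ is then $-\log|S|$; see \cite[Chapter II]{Garnett}.

Let $G=SO(n,\C)$ act by conjugation on symmetric matrices, with $|f|^2=4\tr(ff^*)$. Then $\PP$ is the set of Hermitian metrics compatible with the pairing. Equation (\ref{main}) for $\Phi=fdz$ is Hitchin's equation
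\[\partial_{\bar z}(h^{-1}\partial_zh)=[f,h^{-1}f^*h].\]
Let $Y$ be the cone of symmetric matrices with characteristic polynomial of the form $\lambda^n-q$. If $q\neq0$, the eigenvalues are distinct, so the eigenlines are orthogonal and not isotropic. The matrix is then $G$-conjugate to a diagonal matrix and is stable. Hence (A) holds, and $m(f)^2=4n|q|^{2/n}$.

Take $g=4n|dz|^2$, so that $\psi=\frac1n\log|q|$ and $T=\{|q|<1\}$. A holomorphic map $\gamma:T\to G$ is an inner structure if and only if the singular values of $\gamma f\gamma^{-1}$ have mean square at most $1$. Their product is $|q|$, so in that case they all tend to $1$ at $\partial T$. The logarithm of the operator norm is subharmonic and bounded above. By the maximum principle, as in Lemma \ref{majorant}, the condition is equivalent to
\begin{equation}\label{contraction}
\|\gamma f\gamma^{-1}\|\leq1\quad\text{on }T.
\end{equation}
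Since $\Inn(\Phi)$ is nonempty, the function $f_0=\gamma_0f\gamma_0^{-1}$ of the introduction exists.

\begin{proof}(of Theorem \ref{Higgs})
(1) On a bounded component there is only one inner structure. By Theorem \ref{correspondence}, it remains to match the inner structures on an unbounded component $T_0$ with the lattices on $T_0$.

Write an inner structure as $\gamma\gamma_0$. By Lemma \ref{majorant}, $\|\gamma^{\pm1}\|\leq|S|^{-p}$ for some integer $p$. So $S^p\gamma^{\pm1}$ are bounded, and $\gamma$ has unitary boundary values almost everywhere. Put $M=\gamma^{-1}H^2$. It is closed, is invariant under $\zeta$, and lies between $S^pH^2$ and $S^{-p}H^2$. It is invariant under $f_0$ by (\ref{contraction}). The space $H^2$ is its own annihilator, so the annihilator of $M$ is $\gamma^tH^2=M$. Thus $M$ is a lattice. It determines $\gamma$ up to a constant unitary left factor, so it determines the inner structure.

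Conversely, let $M$ be a lattice. The subspace $S^pM\subset H^2$ is invariant under $\zeta$ and contains $S^{2p}H^2$. By the Beurling--Lax theorem \cite{Helson}, it equals $\Theta H^2$, where $\Theta$ is a bounded holomorphic $n\times n$ matrix function with unitary boundary values. Moreover $S^{2p}\Theta^{-1}$ is bounded and holomorphic. So $\gamma=S^p\Theta^{-1}$ is holomorphic and invertible in the disk, and $M=\gamma^{-1}H^2$. All these functions are of bounded type, hence are determined by their boundary values.

Self-duality gives $\gamma\gamma^tH^2=H^2$. So $\gamma\gamma^t$ is a constant symmetric unitary matrix, which we may write as $uu^t$ with $u$ unitary. Replace $\gamma$ by $u^{-1}\gamma$, and multiply on the left by a real reflection if necessary. Then $\gamma$ takes values in $SO(n,\C)$. Finally $\gamma f_0\gamma^{-1}$ preserves $H^2$, and its boundary values have norm at most $1$. So it has norm at most $1$ in the disk, and $\gamma\gamma_0$ is an inner structure.

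(2) This follows from Theorems \ref{correspondence} and \ref{dichotomy}, since $SO(n,\C)$ is not abelian for $n\geq3$.

(3) Let $R$ be a positive integer, and let $\Omega$ be a component of $\{|q|<R\}$, identified with the disk. The function $q/R$ is inner there. By Frostman's theorem \cite[Chapter II]{Garnett},
\[Q_c=\frac{R(q-c)}{R^2-\bar cq}\]
is a Blaschke product for all $|c|<R$ outside a set of capacity zero. Take $c$ outside the countably many exceptional sets, and take $R>|c|+1$. Then $|Q_c|\leq|q-c|$.

Suppose that $-\log|q-c|$ has a positive harmonic minorant on a component of $\{|q-c|<1\}$. Extended by zero, it is a nonzero nonnegative subharmonic minorant of $-\log|Q_c|$ on some $\Omega$. This is impossible, because the circular means of $\log|Q_c|$ tend to zero. So $q-c$ is of Blaschke type, and (2) applies.
\end{proof}

\begin{proof}(of Theorem \ref{plane})
In a holomorphic trivialization of $u^*T^{1,0}\mathbb H^2$, the differential of $u$ gives entire functions $\alpha_0,\beta_0$ with $\alpha_0\beta_0=q$. The metric $e^w$ of this bundle satisfies
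\[\triangle w=2\big(|\alpha_0|^2e^w-|\beta_0|^2e^{-w}\big).\]
Conversely, such data determine a harmonic map up to $PSL(2,\R)$; see \cite{Hitchin}. Up to a change of trivialization, $(\alpha_0,\beta_0)$ is determined by the divisor of $\alpha_0$, which may be any part of the divisor of $q$.

Fix one pair for each such divisor. Apply Theorem \ref{correspondence} to $G=\C^*$ with weights $\pm1$, to $\Phi=\sqrt2(\alpha_0,\beta_0)dz$, and to $g=4|dz|^2$. As in (\ref{contraction}), the inner structures are the pairs $(\alpha,\beta)=(\gamma\alpha_0,\gamma^{-1}\beta_0)$ on $\{|q|<1\}$ with $|\alpha|,|\beta|\leq1$. All zeros of $q$ lie in this set. So every factorization in the statement arises from exactly one divisor.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} O. Biquard and P. Boalch, \emph{Wild non-abelian Hodge theory on curves}, Compos. Math. 140 (2004).
\bibitem{Donaldson} S. K. Donaldson, \emph{Boundary value problems for Yang--Mills fields}, J. Geom. Phys. 8 (1992).
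\bibitem{DW} D. Dumas and M. Wolf, \emph{Polynomial cubic differentials and convex polygons in the projective plane}, Geom. Funct. Anal. 25 (2015).
\bibitem{Garnett} J. B. Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.
\bibitem{Heinz} E. Heinz, \emph{On certain nonlinear elliptic differential equations and univalent mappings}, J. Analyse Math. 5 (1956/57).
\bibitem{HKN} U. Hellsten, B. Kjellberg and F. Norstad, \emph{Subharmonic functions in a circle}, Ark. Mat. 8 (1970).
\bibitem{Helson} H. Helson, \emph{Lectures on invariant subspaces}, Academic Press, 1964.
\bibitem{Hitchin} N. J. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).
\bibitem{Ivrii} O. Ivrii, \emph{Prescribing inner parts of derivatives of inner functions}, arXiv:1702.00090.
\bibitem{KN} G. Kempf and L. Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. 732, Springer, 1979.
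\bibitem{KR} D. Kraus and O. Roth, \emph{Critical points of inner functions, nonlinear partial differential equations, and an extension of Liouville's theorem}, arXiv:0708.4001.
\bibitem{Li} Q. Li, \emph{On the uniqueness of vortex equations and its geometric applications}, arXiv:1710.10729.
\bibitem{LM2} Q. Li and T. Mochizuki, \emph{Isolated singularities of Toda equations and cyclic Higgs bundles}, arXiv:2010.06129.
\bibitem{LM3} Q. Li and T. Mochizuki, \emph{Harmonic metrics of generically regular semisimple Higgs bundles on non-compact Riemann surfaces}, arXiv:2210.08215.
\bibitem{Mochizuki} T. Mochizuki, \emph{Good wild harmonic bundles and good filtered Higgs bundles}, SIGMA 17 (2021).
\bibitem{Potapov} V. P. Potapov, \emph{The multiplicative structure of $J$-contractive matrix functions}, Amer. Math. Soc. Transl. (2) 15 (1960).
\bibitem{Schwarz} G. W. Schwarz, \emph{The topology of algebraic quotients}, Progr. Math. 80, Birkh\"auser, 1989.
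\bibitem{Simpson88} C. T. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).
\bibitem{Simpson90} C. T. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).
\bibitem{VW} S. Venugopalan and C. T. Woodward, \emph{Classification of affine vortices}, arXiv:1301.7052.
\end{thebibliography}
\end{document}
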